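\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\mes}{mes}\DeclareMathOperator{\len}{len}\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}\newtheorem{cd}[thm]{Condition}\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Multi-frequency localization]{Anderson localization for multi-frequency analytic quasiperiodic Schr\"odinger operators at every Diophantine frequency}
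\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Anderson localization, at any fixed Diophantine frequency and almost every phase, for perturbative quasiperiodic Schr\"odinger operators with an analytic potential on a torus $\T^b$ of arbitrary dimension. On $\Z$ the potential only has to be non-constant. On $\Z^d$ we impose a non-degeneracy condition which is open and dense, and which reduces to non-constancy for $b=1$. The new tools are a lattice point count of Pila--Wilkie type for resonant sites and a continuation lemma on the Riemann surface of the eigenvalues.
\end{abstract}
\maketitle

\section{Introduction and main results}

This paper concerns the operators on $\ell^2(\Z^d)$ given by
\begin{equation}
H(\theta)=\varepsilon\Delta+v(\theta+x\omega)\delta_{x,y},\qquad x\omega:=x_1\omega_1+\dots+x_d\omega_d .
\end{equation}
Here $\Delta$ is the adjacency matrix of $\Z^d$, the phase $\theta$ lies in $\T^b=\R^b/\Z^b$, the frequencies $\omega_i$ lie in $\R^b$, and $v:\T^b\to\R$ is real analytic. By Anderson localization we mean that the spectrum is pure point and all eigenfunctions decay exponentially.

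For $b=1$, Cao, Shi and Zhang \cite{CSZ26} proved localization for every non-constant $v$, every Diophantine $\omega$, small $\varepsilon$ and almost every $\theta$. For $b\ge2$, the general localization theorems \cite{BG00,BGS02,Bou07,JLS20} discard a set of frequencies that has no arithmetic description. They cannot be applied to a prescribed frequency, even when $d=1$ and $v=\cos2\pi\theta_1+\cos2\pi\theta_2$. We prove fixed-frequency localization for arbitrary $b$.

\subsection{Main results}
Write $\|\cdot\|_\T$ for the distance to the integer lattice. We use two Diophantine conditions, with $\gamma,\tau>0$:
\begin{align}
\|k\cdot\omega\|_\T&\ge\gamma|k|^{-\tau}\quad\text{for all }k\in\Z^b\setminus\{0\}\qquad(d=1),\label{DC1}\\
\|x\omega\|_\T&\ge\gamma|x|^{-\tau}\quad\text{for all }x\in\Z^d\setminus\{0\}.\label{DC2}
\end{align}
The first implies the second. Almost every $\omega$ satisfies them for suitable $\gamma,\tau$.

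\begin{thm}\label{T1}
Let $d=1$, $b\ge1$, and let $v$ be any non-constant real analytic function on $\T^b$. There is $\varepsilon_0=\varepsilon_0(v,\gamma,\tau)>0$ such that, for every $\omega$ satisfying \eqref{DC1} and every $0\le\varepsilon\le\varepsilon_0$, the operator $H(\theta)$ has Anderson localization for almost every $\theta\in\T^b$.
\end{thm}

If $d,b\ge2$, non-constancy and \eqref{DC2} are not enough. For $d=b=2$, $v=\cos2\pi\theta_1$ and $x\omega=(x_1\alpha,x_2\alpha)$, the operator commutes with a translation and has no eigenvalues. We therefore use the following condition, in which a \emph{curve} is a complex algebraic subset of $\C^b$ of pure dimension one.

\begin{cd}[$D$-nondegeneracy]\label{ND}
No curve of degree at most $D$ has a local branch, at a point of $\R^b$, on which $v$ is constant.
\end{cd}

\begin{thm}\label{T2}
For all $d,b\ge1$ there is $D=D(d,b)$ with the following property. If $v$ is $D$-nondegenerate, there is $\varepsilon_0=\varepsilon_0(v,d,\gamma,\tau)>0$ such that, for every $\omega$ satisfying \eqref{DC2} and every $0\le\varepsilon\le\varepsilon_0$, the operator $H(\theta)$ has Anderson localization for almost every $\theta\in\T^b$.
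\end{thm}

For $b=1$ the only curve is $\C$, so Theorem \ref{T2} contains the localization theorem of \cite{CSZ26}. For larger $b$ the condition is generic and can be checked.

\begin{prop}\label{ex}
A real trigonometric polynomial that is not constant on any real line, such as $\sum_{i=1}^b2^i\cos2\pi\theta_i$, is $D$-nondegenerate for all $D$. Among the real periodic functions that are holomorphic in a given strip and continuous on its closure, the $D$-nondegenerate ones form an open dense set.
\end{prop}

\begin{rem}
Two questions are not settled here. One is the case of degenerate potentials with $d,b\ge2$, under a condition stronger than \eqref{DC2}. The other is whether, for $d=1$ and $b\ge2$, smallness of $\varepsilon$ can be replaced by positivity of the Lyapunov exponent.
\end{rem}

\subsection{Related work}
\subsubsection{One-dimensional phase}
For $d=b=1$, Eliasson \cite{Eli97} obtained pure point spectrum for general analytic potentials and small $\varepsilon$. Exponential localization on $\Z^d$ is due to \cite{CSZ26}. Dynamical proofs, which allow long-range hopping, were given in \cite{WYZ26} for trigonometric polynomials and in \cite{LWYZ26} for analytic $v$. For $d=b=1$, Ge and Jitomirskaya \cite{GJ26} then proved localization wherever the Lyapunov exponent is positive, outside a set of phases of Hausdorff dimension zero. We do not recover these refinements of the case $b=1$.

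\subsubsection{Multi-dimensional phase}
Chulaevsky and Sinai \cite{CS89} studied a class of two-frequency potentials on $\Z$. Bourgain and Goldstein \cite{BG00} treated analytic potentials on $\Z$, at a fixed phase and for almost every frequency. Higher-dimensional lattices were handled in \cite{BGS02,Bou07,JLS20}. In \cite{Bou07,JLS20} frequencies are excluded already for the fixed-energy Green's function estimate, in a way that depends on the potential. Proposition \ref{LDT} gives that estimate under \eqref{DC2} and Condition \ref{ND} alone. To our knowledge, no fixed-frequency localization theorem for general analytic potentials was available when $b\ge2$.

\subsection{Main ideas and new ingredients of the proof}
The framework is multi-scale analysis with Schur complements and Cartan's estimate, as in \cite{BGS02,Bou07}. As in \cite{Eli97,GS11,GSV19,CSZ26}, we study eigenvalues through local characteristic polynomials and carry lower bounds for their differences from scale to scale. If a box of size $N$ has $\nu$ resonant sites, the resultant has about $\nu^2$ factors, so this method needs $\nu^2\ll N$. For $b=1$, $\nu$ is bounded. For $b\ge2$, equidistribution gives only $\nu\le N^{d-c}$. We overcome this in two ways.

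\subsubsection{Counting by the determinant method}
Under Condition \ref{ND} we prove the large deviation estimate along every curve of bounded degree. The determinant method \cite{BP89,PW06} then gives $\nu\le N^\kappa$ with $\kappa$ small, which in turn yields the estimate along curves at the next scale. Lattice points near definable sets were counted in \cite{Hab18}. We need polynomial dependence on the complexity, which comes from \cite{BN19}.

\subsubsection{Continuation on a few sheets}
For degenerate $v$ and $d=1$ we have no such bound at every phase. At most phases, however, eigenvalues that resonate have almost the same gradient. (A dichotomy between equal and distinct velocities also appears in \cite{GJ26}.) Sard's theorem then places the resonant sites near a few hyperplanes, so they are sparse at a suitable scale. Starting from such phases, we continue a hypothetical resonance along the Riemann surface of the eigenvalues. A subharmonic weight confines the continuation to a few sheets.

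\subsection{Organization of the paper}
In \S\ref{S2} we prove the fixed-energy estimates, in \S\ref{S3} we eliminate double resonances, and in \S\ref{S4} we deduce both theorems. The appendices contain the counting results, the Cartan and Schur complement lemmas, and the facts about Condition \ref{ND}.

\subsection{Some notation in the paper}
\emph{Case I} and \emph{Case II} are the settings of Theorems \ref{T1} and \ref{T2}. We assume $0<\varepsilon\le1$ and $\omega_i\in[0,1)^b$. The constants $C,c$ and the meaning of ``large'' depend only on $v,d,\gamma,\tau$.

On $\Z^d$, $|x|$ is the maximum norm and $Q_N=\{|x|\le N\}$. A rectangle is a product of finite integer intervals. We write $H_\Lambda$ for the restriction to $\Lambda$, $G_\Lambda=(H_\Lambda-E)^{-1}$, and $\|u\|_S$ for the $\ell^2$ norm of $u$ on $S$. Energies are real unless stated otherwise. For $K\subset\C^b$, let $\len K$ be the sum of the outer Lebesgue measures of its $2b$ real coordinate projections. It is subadditive, and $\len K\ge\operatorname{diam}K$ if $K$ is connected.

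We may assume that \emph{$v$ has no period outside $\Z^b$}. Indeed, dividing by the group of periods gives $v(\theta)=v'(P\theta)$ with an integer matrix $P$ of full row rank. In Case I, $P\omega$ satisfies \eqref{DC1} with a new $\gamma$. In Case II, $P$ is invertible, $v'$ is $D$-nondegenerate, and $\|(\det P)x\omega\|_\T\le C\|P(x\omega)\|_\T$.

In Case I, the Erd\H os--Tur\'an--Koksma inequality \cite{DT97} gives $c_0=c_0(b,\tau)\in(0,1]$ such that each cube of side $m^{-c_0}$ in $\T^b$ contains at most $Cm^{1-bc_0}$ of the points $\theta+x\omega$, $|x|\le m$. In Case II put $c_0=1$. Set
\[
\beta=c_0/8,\qquad\kappa=\beta^2/(20b),\qquad\delta_N=e^{-N^\beta},\qquad\mu_N=1+1/\log N,
\]
and let $D$ be given by Proposition \ref{count}. A small exponent $\sigma=\sigma(b,\tau)<\beta/2$ is fixed in \S\ref{scale}. To a scale $N$ we attach
\[
s_j=\big\lceil(\log N)^{(2/\sigma)^{j+1}}\big\rceil\quad(j=0,1,2),\qquad r=e^{-7s_0}.
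\]
Thus $s_0^\sigma\ge\log^2N$ and $s_{j+1}^\sigma\ge s_j^2/2$.

\section{Multi-scale analysis}\label{S2}

\subsection{Regular sites}
\begin{defn}
Let $\Lambda$ be a rectangle or $\Z^d$, let $T=H_\Lambda(z)-E$ and $0<\mu\le2$. A site $x\in\Lambda$ is \emph{$(s,\mu)$-regular in $\Lambda$} if every $u:\Lambda\to\C$ satisfies
\begin{equation}\label{reg}
|u(x)|\le s^{-2d}e^{-\mu s}\|u\|_{x+Q_{s+1}}+e^s\|Tu\|_{x+Q_s}.
\end{equation}
\end{defn}

\begin{lem}\label{pave}
Let $s$ be large, and let all sites of a rectangle $\Lambda$ outside a set $\cR$ be $(s,\mu)$-regular in $\Lambda$. If $a$ is real and $|a(x)-a(y)|\le\mu|x-y|$, then
\[
\|e^au\|\le e^{4s}\|e^aTu\|+2\|e^au\|_{\cR}.
\]
In particular, $e^aTe^{-a}$ has at most $\#\cR$ singular values below $e^{-4s}$.
\end{lem}
\begin{proof}
Multiply \eqref{reg} by $e^{a(x)}$ and take the $\ell^2$ norm over $x\notin\cR$. This gives $\|e^au\|_{\Lambda\setminus\cR}\le\frac12\|e^au\|+\frac12e^{4s}\|e^aTu\|$. For the last claim, take $u$ vanishing on $\cR$.
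\end{proof}

\subsection{Statement of the inductive hypothesis}
Let $\Omega_N=\R^b$ in Case I. In Case II let $\Omega_N=\{|\Im z|\le h\mu_N\}$, with $h$ from Lemma \ref{cpt}. We call $z\in\Omega_N$ \emph{$N$-good} for $E$ if
\begin{equation}\label{good}
|G_\Lambda(z,E)(x,y)|\le\exp(N^{1-2\beta}-\mu_N|x-y|)\quad\text{for all rectangles }\Lambda\subset Q_N\text{ and }x,y\in\Lambda .
\end{equation}
Let $\cB_N(E)$ be the set of the other points of $\Omega_N$. Poisson's formula in $\Lambda\cap(x+Q_s)$ involves only boundary sites at distance $s$ from $x$. Hence, for large $s$:
\begin{equation}\label{gr}
\parbox{0.85\textwidth}{if $z+x\omega$ satisfies \eqref{good} at scale $s$ up to a factor $4$, then $x$ is $(s,\mu)$-regular in every rectangle containing it, for all $\mu\le1+1/(2\log s)$.}
\end{equation}

\begin{prop}\label{LDT}
There are $N_1$ and $\varepsilon_0>0$ such that, for $\varepsilon\le\varepsilon_0$, $N\ge N_1$ and all $E$, the following statement $(\mathrm L_N)$ holds.
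\begin{itemize}
\item Case I: $\mes(\cB_N(E)\cap[0,1]^b)\le\delta_N$.
\item Case II: $\len\big(\cB_N(E)\cap\cC\cap\{\Re z\in[-1,1]^b\}\big)\le\delta_N$ for each curve $\cC$ of degree at most $D$.
\end{itemize}
\end{prop}

By Fubini's theorem, the second bound implies the first. We begin with the counting consequence of $(\mathrm L_s)$.

\begin{lem}\label{few}
There is a constant $A$ with the following property. Let $s$ be large, assume $(\mathrm L_s)$, and let $s^A\le m\le\exp(s^\beta/A)$. For every $z\in\Omega_s$ and $E$, the conclusion of \eqref{gr} holds for all $x\in Q_m$ outside a set $\cR$ with $\#\cR\le m^{1-4\beta}$. In Case II, $\#\cR\le m^\kappa$.
\end{lem}
\begin{proof}
Approximate $\theta\mapsto v(\theta+i\Im z)$ on $[-2,3]^b$, within $e^{-s^2}$, by a polynomial of degree at most $s^C$. Reduce each $x\omega$ modulo $\Z^b$. Let $Y\subset[0,1]^b$ be the set where the resulting matrices violate \eqref{good} at scale $s$ with the right side doubled. By Cramer's rule, $Y$ is semi-algebraic of complexity $s^C$. By the resolvent identity, $Y+i\Im z\subset\cB_s(E)$, and off $Y$ the true matrices satisfy \eqref{good} up to a factor $4$. Take $\cR=\{x\in Q_m:\Re z+x\omega\in Y+\Z^b\}$.

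In Case II, Proposition \ref{count} gives $\#\cR\le s^Cm^{\kappa/2}$. In Case I, $\mes Y\le m^{-A}$. By (SA1) and (SA2) in Appendix \ref{AppA}, $Y$ is covered by $s^Cm^{(b-1)c_0}$ cubes of side $m^{-c_0}$. Hence $\#\cR\le s^Cm^{1-c_0}$. Both bounds suffice if $A$ is large.
\end{proof}

With $s=s_0$, the lemma applies to all $N^c\le m\le N$, for any fixed $c>0$ and large $N$.

\subsection{The initial step}
Consider the set $\{|v-E|\le\delta\}$. In Case I its measure is at most $C\delta^c$, uniformly in $E$. This follows from Lemma \ref{cartan}, since the oscillation of $v$ on real balls of a fixed radius is bounded below. In Case II, Lemmas \ref{cpt} and \ref{curve} give the same bound for $\len$ of its intersection with $\cC\cap\{|\Im z|\le2h\}$, when $\Re z$ is restricted to any unit cube.

If $\varepsilon\le e^{-10N}$ and $|v(z+x\omega)-E|>2\exp(-N^{1-2\beta})$ for all $x\in Q_N$, then $z$ is $N$-good by the Neumann series. The remaining $z$ have size at most $CN^d\exp(-cN^{1-2\beta})\le\delta_N$ for $N\ge N_1$. So, for any $N_1'$, we can choose $\varepsilon_0$ such that $(\mathrm L_N)$ holds for $N_1\le N\le N_1'$.

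\subsection{The general inductive step}
Let $N>N_1'$, with $N_1'$ large, and assume $(\mathrm L_{s_0})$ and $(\mathrm L_{s_1})$. Fix $E$, a point $z_0\in\Omega_N$, a rectangle $\Lambda\subset Q_N$ and a weight $a(x)=\pm\mu_Nx_i$. Put $T(z)=e^a(H_\Lambda(z)-E)e^{-a}$.

By Lemmas \ref{few} and \ref{pave}, $T(z_0)$ has at most $\nu=N^{1-4\beta}$ singular values below $e^{-4s_0}$. Lemma \ref{schur} gives a holomorphic $f$ on $B(z_0,20r)$ with
\[
|f|\le1,\qquad\|T^{-1}\|\le4e^{4s_0}|f|^{-1},\qquad|f|\ge(1+\|T^{-1}\|)^{-\nu}.
\]
If $z+x\omega$ is $s_1$-good for all $x\in Q_N$, then $\|T(z)^{-1}\|\le e^{4s_1}$ by Lemma \ref{pave}. Thus $|f(z)|\ge e^{-M'}$ with $M'=5\nu s_1$. By $(\mathrm L_{s_1})$, the other points of $B(z_0,3r)$ have measure (Case I), or $\len$ on $\cC$ (Case II), at most $CN^d\delta_{s_1}\ll r^b$. So the hypothesis of Lemma \ref{cartan}, respectively Lemma \ref{curve}, holds.

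Take $M=\frac12N^{1-2\beta}$. Outside a set of size $C\exp(-cN^{2\beta}/s_1)$ in $B(z_0,r)$, we get $|f|>e^{-M}$ and hence $\|T^{-1}\|\le\exp(N^{1-2\beta})$. These bounds, for all $\Lambda$ and all $2d$ weights, imply \eqref{good}. Summing over $\Lambda$, $a$ and $Cr^{-2b}$ balls gives $(\mathrm L_N)$. This proves Proposition \ref{LDT}.\qed

\subsection{Nonresonance implies regularity}
\begin{lem}\label{ann}
Let $N$ be large and $\theta$ real. Let $\Lambda\ni0$ be a rectangle or $\Z^d$, and $T=H_\Lambda(\theta)-E$. If $\|Tu\|\ge\delta_N\|u\|$ for all $u$ supported in $\Lambda\cap Q_N$, then $0$ is $(N,\frac16)$-regular in $\Lambda$.
\end{lem}
\begin{proof}
Take $\cR$ from Lemma \ref{few} with $s=s_0$ and $m=N$. Given $u$, put $U(L)=\|u\|_{Q_L}$, $F=\|Tu\|_{Q_N}$ and $t=\lfloor N^{2\beta}\rfloor$. Consider the disjoint annuli $\{L-t<|x|<L+t\}$, where $L\le N-t$ is an odd multiple of $t$. At least $2N/(5t)$ of them miss $\cR$.

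For such an $L$, apply Lemma \ref{pave} in $\Lambda\cap Q_{L+t-1}$ to the restriction of $u$, with $a(x)=(t-1-||x|-L|)_+$. This weight vanishes on $\cR$ and at $|x|=L+t-1$. Therefore
\[
\|u\|_{\{L\le|x|\le L+1\}}\le Ce^{4s_0}\big(F+e^{-t}U(L+t)\big).
\]
The hypothesis, applied to $u1_{Q_L}$, gives $\delta_NU(L)\le F+C\|u\|_{\{L\le|x|\le L+1\}}$. Hence
\[
U(L-t)\le U(L)\le e^{-t/2}U(L+t)+\delta_N^{-2}F .
\]
Since $U$ is nondecreasing, iteration gives $|u(0)|\le e^{-N/5}U(N)+2\delta_N^{-2}F$. This implies \eqref{reg}.
\end{proof}

\section{Elimination of double resonances}\label{S3}

\subsection{Statement and the initial step}
A real pair $(\theta,E)$ is \emph{$N$-resonant} if $\|(H(\theta)-E)u\|\le\delta_N\|u\|$ on a one-dimensional subspace of $\ell^2(Q_N)$. It is \emph{doubly $N$-resonant} if this holds on a two-dimensional subspace. In these cases $H_\Lambda(\theta)$ has one, respectively two, eigenvalues within $\delta_N$ of $E$, for every rectangle $\Lambda\supset Q_N$. Define
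\begin{align*}
\cS_N&=\{\theta\in\T^b:\ (\theta,E)\text{ is doubly $N$-resonant for some }E\},\\
\cD_N(\phi)&=\{\theta\in\T^b:\ (\theta,E)\text{ and }(\theta+\phi,E)\text{ are both $N$-resonant for some }E\}.
\end{align*}
Call $\phi$ \emph{$N$-admissible} if $\|\phi+y\omega\|_\T\ge e^{-N^\sigma}$ for all $|y|\le10N$.

\begin{prop}\label{DR}
There are $N_2$ and $\varepsilon_0>0$ such that, for $\varepsilon\le\varepsilon_0$ and $N\ge N_2$,
\[
\mes\cS_N\le e^{-N^\sigma},\qquad\mes\cD_N(\phi)\le e^{-N^\sigma}\quad\text{for all $N$-admissible }\phi.\tag{$\mathrm M_N$}
\]
\end{prop}

We start with the initial step. On real balls of a fixed radius, $\sup|v(\cdot+\psi)-v|\ge c\|\psi\|_\T$. Otherwise, compactness and the identity theorem would give either a nonzero period or a direction $\xi$ with $\partial_\xi v\equiv0$.

Let $2d\varepsilon\le\delta_N$ and $\theta\in\cS_N\cup\cD_N(\phi)$. Then $|v(\theta+x\omega+\psi)-v(\theta+x\omega)|\le4\delta_N$ for some $x\in Q_N$ and some $\psi$ in a list of $CN^d$ shifts, all with $\|\psi\|_\T\ge e^{-N^\sigma}$. By Lemma \ref{cartan}, such $\theta$ have measure at most $CN^{2d}\exp(-cN^{\beta-\sigma})\le e^{-N^\sigma}$ for $N\ge N_2$. So $(\mathrm M_N)$ holds on any prescribed finite range $N_2\le N\le N_2'$ if $\varepsilon_0$ is small.

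The next lemma passes from one scale to a smaller one.

\begin{lem}\label{red}
Let $N$ be large, $s\ge\log^2N$ and $L\le N$. Suppose that $\|(H(\theta)-E)u\|\le e^{-2s}\|u\|$ on a nonzero subspace $V\subset\ell^2(Q_L)$. Then $(\theta+x\omega,E)$ is $s$-resonant for some $x\in Q_L$. If $\dim V\ge2$, then either two such sites are more than $10s$ apart, or $(\theta+x\omega,E)$ is doubly $10s$-resonant for some $x\in Q_L$.
\end{lem}
\begin{proof}
If $(\theta+x\omega,E)$ is not $s$-resonant, Lemma \ref{ann} gives $|u(x)|\le2e^{-s/6}\|u\|$ for $u\in V$. So restricting $u$ to the resonant sites changes it by at most $e^{-s/7}\|u\|$. In particular, resonant sites exist. If they all lie within $10s$ of one of them, the restricted vectors give the second alternative.
\end{proof}

\subsection{Choice of scale}\label{scale}
Put
\[
q=2(b\tau+2)/\kappa,\qquad n_j=\lfloor N^{\beta q^{j-2b}/2}\rfloor\quad(0\le j\le2b),\qquad s_*=\lfloor N^{4\sigma/\beta^2}\rfloor .
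\]
Fix $\sigma$ so small that $s_*^{C_*}\le n_1^{\kappa/2}$, where $C_*=C_*(b)\ge1$ is the constant in the next proof. In Case I, call a site $x$ \emph{marked} for $(\theta,E)$ if $H_J(\theta+x\omega)$ has an eigenvalue within $\delta_{s_*}$ of $E$ for some interval $J\subset Q_{s_*}$. Call $n$ \emph{sparse} for $(\theta,E)$ if, for each $x\in Q_N$, the interval $x+Q_{25n}$ contains at most $n^\kappa$ marked sites.

\begin{lem}\label{sparse}
In Case I, for large $N$, there is a set $\mathcal X\subset\T^b$ of measure at most $e^{-N^{2\sigma}}$ such that, for $\theta\notin\mathcal X$ and every $E$, all but at most $b-1$ of the scales $n_1,\dots,n_{2b}$ are sparse.
\end{lem}
\begin{proof}
Write $s=s_*$ and $\delta=\delta_s$. Replace $v$ by a real polynomial as in Lemma \ref{few}. The eigenvalues of the resulting Jacobi matrices on the intervals $J\subset Q_s$ are simple. They form a family $\mathcal F$ of at most $Cs^3$ analytic semi-algebraic functions near $[0,1]^b$, each of complexity $s^C$. Let $p_x\in[0,1)^b$ represent $\theta+x\omega$. Let $\mathcal X$ be the set of $\theta$ such that, for some $x,x'\in Q_{2N}$ and $\lambda,\lambda'\in\mathcal F$, one of the following holds:
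\begin{enumerate}
\item[(i)] $|\lambda(p_x)-\lambda'(p_{x'})|\le4\delta$ and $|\nabla\lambda(p_x)-\nabla\lambda'(p_{x'})|>\delta^{1/2}$;
\item[(ii)] $|\nabla\lambda(p_x)|\le\delta^{1/4}$.
\end{enumerate}
By (SA4), event (i) has measure at most $s^C\delta^{1/2}$. In event (ii), by (SA3), $\lambda(p_x)$ lies in one of $s^C$ fixed intervals of length $C\delta^{1/4}$. Put $s'=\lfloor s^\beta/20\rfloor$. By $(\mathrm L_{s'})$ and Lemma \ref{pave}, $H_J$ has an eigenvalue at distance less than $e^{-4s'}$ from a given energy only on a set of measure $Cs\delta_{s'}$. So (ii) has measure at most $s^C\delta_{s'}$. Summing over $x,x',\lambda,\lambda'$ gives $\mes\mathcal X\le e^{-N^{2\sigma}}$.

Fix $\theta\notin\mathcal X$ and $E$. Each marked $x\in Q_{2N}$ has some $\lambda\in\mathcal F$ with $|\lambda(p_x)-E|\le2\delta$. All the gradients $\nabla\lambda(p_x)$ so obtained are within $\delta^{1/2}$ of one of them, say $g$, and $|g|>\delta^{1/4}$. By (SA3) applied to $p\mapsto\lambda(p)-g\cdot p$, the numbers $g\cdot p_x$ lie in $s^C$ intervals of length $C\delta^{1/2}$. So, with $e=g/|g|$, the marked sites fall into at most $s^{C_*}$ classes, and $|e\cdot(p_x-p_{x'})|\le\delta^{1/4}$ within each class.

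Let $\Pi(x,k)=x\omega-k$ on $\R^{1+b}$. If $w_1,\dots,w_b\in\Z^{1+b}$ are independent and have norm at most $R$, then
\begin{equation}\label{det}
|\det(\Pi w_1,\dots,\Pi w_b)|=|\det((1,\omega),w_1,\dots,w_b)|\ge cR^{-b\tau}.
\end{equation}
Indeed, the second determinant equals $k_0+k\cdot\omega$ for a nonzero integer vector $(k_0,k)$ of norm at most $CR^b$. Define
\[
\Gamma_j=\{w=(x,k)\in\Z^{1+b}:\ |x|\le50n_j,\ |\Pi w|\le\sqrt b,\ |e\cdot\Pi w|\le\delta^{1/4}\}.
\]
By \eqref{det}, $\Gamma_j$ spans a space of dimension at most $b-1$. So its span equals that of $\Gamma_{j-1}$ for all but at most $b-1$ indices $j\ge1$.

For such a $j$, take a basis of the span from $\Gamma_{j-1}$, and complete it with standard basis vectors to $b$ independent vectors. By \eqref{det} and Cramer's rule, each $w\in\Gamma_j$ has coefficients $O(n_{j-1}^{b\tau})$ in this basis. Hence $|w|\le Cn_{j-1}^{b\tau+1}\ll n_j^{\kappa/2}$. Two sites of the same class in $x+Q_{25n_j}$ differ by the first coordinate of an element of $\Gamma_j$. So each class has at most $n_j^{\kappa/2}$ sites there, and $n_j$ is sparse.
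\end{proof}

\subsection{Continuation on a few sheets}
Let $\pi:X\to\mathbb D$ be a proper holomorphic map from a possibly disconnected Riemann surface to the unit disc, and let $I_0=[-\frac12,\frac12]$. Let $\varphi,w:X\to[-\infty,0]$ be continuous and, on each component, subharmonic or identically $-\infty$. Let $\cA(M,\eta)$ be the set of $t\in I_0$ over which there is a point with $\varphi\le-M$ and $w\ge-\eta$.

\begin{lem}\label{cont}
There is an absolute constant $c_1>0$ with the following property. Suppose that over almost every $t\in I_0$ at most $S$ points satisfy $w\ge-1$. If $M>0$, $0<\eta\le c_1$, $l\ge1$ and $\mes\cA(M,\eta)\ge e^{-l}$, then
\[
\mes\cA\big(c_1M/(Sl),\ \eta/c_1\big)\ge\tfrac12 .
\]
\end{lem}
The point is that the degree of $\pi$ does not enter.
\begin{proof}
Let $G$ and $g$ be the Green functions of $X$ and $\mathbb D$, with $G=0$ between different components. Then $\sum_{p'\in\pi^{-1}(t)}G(p,p')=g(\pi p,t)$, counting multiplicity. Let $\mu$ be Lebesgue measure on $I_0$ lifted to all sheets. Its potential $G\mu$ is continuous, tends to $0$ at infinity, and is bounded by an absolute constant $C_1$.

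If $0\le\rho\le C\mu$, then $G\rho$ is continuous, because $G\rho$ and $G(C\mu-\rho)$ are both lower semicontinuous. By the minimum principle, a nonnegative superharmonic function that dominates $G\rho$ on the support of $\rho$ dominates it on $X$.

Choose measurably, over each $t\in\cA(M,\eta)$, one point with $\varphi\le-M$ and $w\ge-\eta$. Let $\rho$ be the corresponding lift of normalized Lebesgue measure on $\cA(M,\eta)$, and let $\Phi=G\rho$. The sum of $\Phi$ over a fibre is the Green potential of $\pi_*\rho$ in $\mathbb D$. It is at most $Cl$ everywhere, and at least $\frac15$ on $I_0$. Domination gives
\begin{equation}\label{dom}
\varphi\le-M\Phi/(Cl)\quad\text{on }X .
\end{equation}
Put $\eta'=20C_1\eta\le1$ and $F=\{w<-\eta'\}$. Domination also gives $G(1_F\mu)\le-C_1w/\eta'$. By the symmetry of $G$,
\[
\int_F\Phi\,d\mu=\int G(1_F\mu)\,d\rho\le C_1\eta/\eta'=\tfrac1{20}.
\]
So, for $t$ in a set of measure at least $\frac12$, the points of $F$ contribute at most $\frac1{10}$ to the fibre sum. One of the at most $S$ remaining points has $\Phi\ge1/(10S)$. Now apply \eqref{dom}.
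\end{proof}

\subsection{The general inductive step}
Let $N>N_2'$, with $N_2'$ large, and assume $(\mathrm M_s)$ for $N_2\le s<N$. Suppose that $\cS_N$, or $\cD_N(\phi)$ with $\phi$ admissible, has measure greater than $e^{-N^\sigma}$. In the first case put $\phi=0$. To each $\theta$ in this set assign an energy $E(\theta)$ as in the definition.

\medskip\noindent\textbf{Step 1: passing to a sparse scale.}
In Case I, discard the $\theta$ for which $\theta$ or $\theta+\phi$ lies in $\mathcal X$. For the others, choose $n\in\{n_1,\dots,n_{2b}\}$ that is sparse for both $(\theta,E(\theta))$ and $(\theta+\phi,E(\theta))$. In Case II take $n=n_{2b}$.

Since $\delta_N\le e^{-2n}$, Lemma \ref{red} applies with $s=n$. Use the pigeonhole principle on $n$, on the sites given by that lemma, and on cubes of side $e^{-5s_*}$ in $(\theta,E)$. Then shift the phase to one of these sites. We obtain a scale $n$, a shift $\psi$, a set $\cA$ of outer measure at least $e^{-Cs_*}$, and a point $\theta_0\in\cA$ with $E_0=E(\theta_0)$. All $\theta\in\cA$ satisfy $|\theta-\theta_0|+|E(\theta)-E_0|\le Ce^{-5s_*}$, and one of the following holds throughout $\cA$.
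\begin{enumerate}
\item[(S)] $\psi=0$, and $(\theta,E(\theta))$ is doubly $10n$-resonant.
\item[(D)] $(\theta,E(\theta))$ and $(\theta+\psi,E(\theta))$ are $n$-resonant, and $\|\psi+y\omega\|_\T\ge e^{-N^\sigma}$ for $|y|\le10n$.
\end{enumerate}
The last inequality holds because either $\psi=y'\omega$ with $10n<|y'|\le2N$, or $\psi=\phi+y'\omega$ with $|y'|\le2N$. In Case I, $Q_{25n}$ has at most $n^\kappa$ marked sites for each of $(\theta_0,E_0)$ and $(\theta_0+\psi,E_0)$.

We split (D) further. In case (D1), $\|\psi+y\omega\|_\T\ge e^{-s_2^\sigma}$ for all $|y|\le10n$. In case (D2) this fails for some $y$. We then replace $\psi$ by that $\psi+y\omega$, viewed as a vector with
\[
e^{-N^\sigma}\le|\psi|<e^{-s_2^\sigma}.
\]
The second resonant box then moves, but stays inside $Q_{11n}$. The bound on marked sites still holds in $Q_{12n}$.

\medskip\noindent\textbf{Step 2: the box and the eigenvalue cluster.}
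Apply Lemma \ref{few}, with $s=s_0$ and $m=12n$, at $(\theta_0,E_0)$ and at $(\theta_0+\psi,E_0)$. Put $t=\lfloor n^{2\beta}\rfloor$. We can choose $L$ such that neither exceptional set meets $\{L-t\le|x|\le L\}$. We take $L\in[2n,3n]$ in case (D1), and $L\in[11n,12n]$ otherwise.

Choose a disc $\cU$ centred at $E_0$, with radius in $[e^{-5s_0},2e^{-5s_0}]$, whose boundary is at distance at least $e^{-6s_0}$ from the spectra of $H_{Q_L}(\theta_0)$ and $H_{Q_L}(\theta_0+\psi)$. For complex $|z-\theta_0|\le Cr$, no eigenvalue of $H_{Q_L}(z)$ or $H_{Q_L}(z+\psi)$ meets $\partial\cU$. So their eigenvalues in $\cU$ are the roots of monic polynomials $P(z,\cdot)$ and $P_\psi(z,\cdot)$ with holomorphic coefficients.

A \emph{pair} over $z$ is a root $\lambda$ of $P(z,\cdot)$ together with a root $\lambda'$ of $P_\psi(z,\cdot)$. In case (S), $\lambda'$ is instead a root of $P(z,\cdot)/(\cdot-\lambda)$. Over each $\theta\in\cA$ there is a pair with both entries within $\delta_n$ of $E(\theta)$.

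\medskip\noindent\textbf{Step 3: input from the earlier scales.}
Let $s\in\{s_1,s_2\}$. Each of the following holds for all real $|\theta-\theta_0|\le Cr$ outside a set of measure $N^Ce^{-s^\sigma}$.
\begin{enumerate}
\item[(a)] The eigenvalues of $H_{Q_L}(\theta)$ in $\cU$ are simple and $e^{-3s}$-separated.
\item[(b)] Fix $\psi'$ with $\psi'=\psi$ or $|\psi'|\le r$, and assume $\|\psi'+y\omega\|_\T\ge e^{-s^\sigma}$ for $|y|\le3L$. Then each eigenvalue of $H_{Q_L}(\theta)$ in $\cU$ is at distance at least $e^{-3s}$ from each eigenvalue of $H_{Q_L}(\theta+\psi')$ in $\cU$.
\end{enumerate}
To see this, let $u$ be a unit eigenvector of $H_{Q_L}(\theta)$ with eigenvalue $\lambda\in\cU$. Apply Lemma \ref{pave} at $(\theta_0,E_0)$ with $a(x)=(|x|-L+t)_+$. It gives $\|e^au\|\le Ce^{-s_0}\|e^au\|+2$. Thus $u$ is $O(e^{-t})$ on $\{|x|=L\}$, and $\|(H(\theta)-\lambda)u\|\le Ce^{-t}$. The same applies at $\theta+\psi'$.

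If (a) fails, Lemma \ref{red} puts some $\theta+x\omega$, $x\in Q_L$, in $\cS_{10s}$ or in $\cD_s(y\omega)$ with $10s<|y|\le2L$. If (b) fails, it puts $\theta+x\omega$ in $\cD_s(\psi'+y\omega)$ with $|y|\le2L$. All these shifts are $s$-admissible. So $(\mathrm M_s)$ and $(\mathrm M_{10s})$ give the claim.

\medskip\noindent\textbf{Step 4: the weight.}
We construct a function $W(z,\lambda)\le0$ for $|z-\theta_0|\le Cr$ and $\lambda\in\cU$. It is a finite positive combination of functions $\log|f|$ with $f$ holomorphic, and it has two properties.
\begin{enumerate}
\item[(W1)] $W\ge-n^{-\kappa}$ within distance $Ce^{-5s_*}$ of $(\theta_0,E_0)$.
\item[(W2)] For real $\theta$, at most $n^{2\kappa/\beta}$ eigenvalues $\lambda\in\cU$ of $H_{Q_L}(\theta)$ satisfy $W(\theta,\lambda)\ge-1$.
\end{enumerate}
In Case II take $W=0$. Indeed, Lemmas \ref{few} and \ref{pave} give $\deg P\le(12n)^\kappa$.

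In Case I, let $\mathcal M$ consist of $0$ and the sites of $Q_L$ marked for $(\theta_0,E_0)$. Put $m_0=n^{\kappa/\beta}$, and call $\{x\in Q_L:\dist(x,\mathcal M)<8m_0\}$ the core. For $x\in Q_L$ outside the core, let $m$ be the power of $2$ with $4m\le\dist(x,\mathcal M)<8m$. Let $j=\lfloor x/m\rfloor$ and
\[
I=[(j-1)m,(j+2)m]\cap Q_L .
\]
Then $m\ge m_0$ and $I\cap\mathcal M=\emptyset$. For each $m$ there are at most $Cn^\kappa$ such intervals.

Put $T_{I,\pm}=e^{\pm x/6}(H_I(z)-\lambda)e^{\mp x/6}$. At $(\theta_0,E_0)$ this matrix has at most $(2m)^{1-4\beta}$ singular values below $e^{-4s_0}$, by Lemmas \ref{few} and \ref{pave}. Let $f_{I,\pm}$ be given by Lemma \ref{schur}, and define
\[
W=\sum_{m,I,\pm}\frac{20}{m}\log|f_{I,\pm}| .
\]
Since $I$ has no marked site, Lemma \ref{ann} shows that at $(\theta_0,E_0)$ all its sites are $(s_*,\frac16)$-regular in $I$. So $\|T_{I,\pm}^{-1}\|\le e^{4s_*}$ there, and the bound at most doubles within distance $Ce^{-5s_*}$. At such points $\log|f_{I,\pm}|\ge-Cs_*m^{1-4\beta}$. Hence $W\ge-Cn^\kappa s_*m_0^{-4\beta}\ge-n^{-\kappa}$, which is (W1).

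If $W(\theta,\lambda)\ge-1$, then $|f_{I,\pm}|\ge e^{-m/20}$ for every term. Hence $|G_I(x,y)|\le4e^{4s_0+m/20-|x-y|/6}$. By Poisson's formula, a unit eigenvector of $H_{Q_L}(\theta)$ with eigenvalue $\lambda$ is at most $e^{-m_0/10}$ at each site outside the core. So it has at least half of its mass on the core. The number of orthonormal vectors with this property is at most twice the size of the core. This gives (W2).

Let $W_\psi$ be the weight constructed in the same way for $H_{Q_L}(z+\psi)$.

\medskip\noindent\textbf{Step 5: continuation.}
On pairs put $\varphi=\log|\lambda-\lambda'|$ and $w=W(z,\lambda)+W_\psi(z,\lambda')$. Let $\mathcal Q=\theta_0+rI_0^b$. Let $\cA(M,\eta)$ now be the closed set of $\theta\in\mathcal Q$ that have a pair with $\varphi\le-M$ and $w\ge-\eta$. By Step 2 and (W1), $\cA(n^\beta-1,2n^{-\kappa})\supset\cA$.

Over a complex coordinate disc of radius $r$, with the other coordinates real, the pairs form an analytic curve that is proper over the disc. Lemma \ref{cont} applies to its normalization, with $S=n^{4\kappa/\beta}$ by (W2).

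We claim the following for $1\le k\le b$ and small $\eta$. If $\cA(M,\eta)$ has relative measure at least $e^{-l}$ in a $k$-dimensional coordinate slice of $\mathcal Q$, then $\cA(M(CSl)^{-k},C^k\eta)$ has relative measure at least $4^{-k}$ in that slice. For $k=1$ this is Lemma \ref{cont}. For $k>1$, a fraction at least $e^{-l}/2$ of the $(k-1)$-dimensional subslices meet $\cA(M,\eta)$ in relative measure at least $e^{-l}/2$. Apply the claim to these subslices. By Fubini's theorem, a fraction at least $2\cdot4^{-k}$ of the lines in the last direction meet the enlarged set in relative measure at least $4^{-k}e^{-l}$. Lemma \ref{cont} on these lines proves the claim.

Take $k=b$ and $l=Cs_*$. Since $(CSl)^b\le n^{5b\kappa/\beta}=n^{\beta/4}$, we conclude:
\begin{equation}\label{out}
\text{a fraction at least $4^{-b}$ of the $\theta\in\mathcal Q$ have a pair with }|\lambda-\lambda'|\le e^{-n^{\beta/2}} .
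\end{equation}

\medskip\noindent\textbf{Step 6: the contradiction.}
In case (S), \eqref{out} contradicts (a) with $s=s_1$, since $N^Ce^{-s_1^\sigma}\ll r^b$. In case (D1) it contradicts (b) with $s=s_2$ and $\psi'=\psi$.

In case (D2), partition $\mathcal Q$ into cubes of side comparable to $r'=e^{-4s_1}$. The cubes lying inside the exceptional set of (a), for $s=s_1$, fill a fraction $o(1)$ of $\mathcal Q$. Consider any other cube. On its complex $Cr'$-neighbourhood the roots of $P$ are holomorphic functions $\lambda_j$. Each has oscillation $O(r')$, and they are $\frac12e^{-3s_1}$-separated. As $|\psi|\ll r'$, the pairs $(\lambda_j(\theta),\lambda_k(\theta+\psi))$ with $j\ne k$ cannot occur in \eqref{out}.

It remains to consider $g_j=\lambda_j(\cdot+\psi)-\lambda_j$. Choose a positive integer $p$ with $r'/2\le|p\psi|\le r'$. By \eqref{DC2}, the shift $\psi'=p\psi$ satisfies the assumption of (b) with $s=s_2$. Since $N^Ce^{-s_2^\sigma}\ll(r')^b$, some $\theta$ in the cube has
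\[
\Big|\sum_{i=0}^{p-1}g_j(\theta+i\psi)\Big|=|\lambda_j(\theta+p\psi)-\lambda_j(\theta)|\ge e^{-3s_2}.
\]
Here $p\le e^{N^\sigma}$, so $|g_j|\ge e^{-2N^\sigma}$ at a real point within $r'$ of the cube. Also $N^\sigma\le s_*\le n^\kappa$. By Lemma \ref{cartan}, the inequality $|g_j|\le e^{-n^{\beta/2}}$ holds on a fraction at most $\exp(-n^{\beta/4})$ of the cube. There are at most $Cn^d$ indices $j$, so \eqref{out} fails again. This proves Proposition \ref{DR}.\qed

\section{Anderson localization}\label{S4}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
For large $N$ and $10N<|y|\le12N$, the shift $y\omega$ is $N$-admissible by \eqref{DC2}. By Proposition \ref{DR} and the Borel--Cantelli lemma, almost every $\theta$ has the following property. For each $x_0\in\Z^d$ and all large $N$, depending on $\theta$ and $x_0$,
\begin{equation}\label{BC}
\theta+x_0\omega\notin\cD_N(y\omega)\qquad\text{whenever }10N<|y|\le12N .
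\end{equation}
Fix such a $\theta$. By Schnol's theorem, for spectrally almost every $E$ the equation $H(\theta)u=Eu$ has a nonzero polynomially bounded solution. It suffices to show that every such $u$ decays exponentially.

By Lemma \ref{ann}, if $(\theta+x\omega,E)$ is not $N$-resonant, then
\begin{equation}\label{dec}
|u(x)|\le e^{-N/6}\|u\|_{x+Q_{N+1}} .
\end{equation}
Choose $x_0$ with $u(x_0)\ne0$. Then \eqref{dec} fails at $x_0$ for all large $N$, so $(\theta+x_0\omega,E)$ is $N$-resonant. Given a large $y$, take $N=\lfloor|y|/11\rfloor$. By \eqref{BC}, the pair $(\theta+(x_0+y)\omega,E)$ is not $N$-resonant. Now \eqref{dec} gives $|u(x_0+y)|\le e^{-|y|/70}$.
\end{proof}

\appendix
\section{Lattice points near semi-algebraic sets}\label{AppA}

A semi-algebraic set has complexity $B\ge2$ if it is described by polynomials whose degrees sum to at most $B$. The complexity of a map is that of its graph. With a bounded number of variables, quantifier elimination increases complexity at most polynomially, and the number of connected components is at most $B^C$; see \cite{BPR06}. We use four facts.
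\begin{enumerate}
\item[(SA1)] If $Y\subset\R^k$ has complexity $B$ and measure at most $\rho^k$, then $Y$ lies within $C\rho$ of $\partial Y$. The set $\partial Y$ has dimension less than $k$ and complexity $B^C$.
\item[(SA2)] (Yomdin--Gromov lemma, \cite[Theorem 1]{BN19}.) A set $Y\subset[0,1]^n$ of dimension at most $k$ and complexity $B$ is the union of the images of at most $B^Cj^k$ maps $\chi:(0,1)^k\to Y$ with $|\partial^\alpha\chi|\le\alpha!$ for $|\alpha|\le j$. Here $j\ge1$ is arbitrary and $C=C(n)$.
\item[(SA3)] Let $F$ be a $C^1$ map of complexity $B$ on an open subset of a cube of side $R$. Then $F(\{|\nabla F|\le\eta\})$ is covered by $B^C$ sets of diameter at most $CR\eta$.
\item[(SA4)] If in addition $F$ is real valued and $Z\subset\R$, then $\{F\in Z,\ |\partial_iF|\ge\eta\}$ meets each line parallel to the $i$-th axis in measure at most $B^C\eta^{-1}\mes Z$.
\end{enumerate}
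Fact (SA3) follows by applying (SA2) with $j=1$ to $\{|\nabla F|\le\eta\}$. Fact (SA4) holds because $F$ has at most $B^C$ intervals of monotonicity on the line.

\begin{lem}\label{thin}
For $k\ge1$ and $\rho_0>0$ there are $p,A,C$ with the following property. If $R\in\mathbb N$ and $Y\subset[-R,R]^k$ has complexity $B$ and measure at most $R^{-A}$, then $Y\cap\Z^k$ is covered by $B^CR^{\rho_0}$ zero sets of nonzero polynomials of degree at most $p$.
\end{lem}
\begin{proof}
We may assume that $R$ is large. Let $J=\binom{p+k}{k}$ and $j=\lceil2k(p+1)/\rho_0\rceil$. Choose $p$ so large that $j^{k-1}\le J/2$. Put $\rho=R^{-\rho_0/k}$, and choose $A$ with $R^{-A/k}\le\rho^j$.

Parametrize $R^{-1}\partial Y$ by (SA2), and divide $(0,1)^{k-1}$ into cubes of side about $\rho$. This gives $B^CR^{\rho_0}$ pieces. By (SA1), every point of $R^{-1}Y$ is within $C\rho^j$ of one of them.

Take integer points $t_1,\dots,t_J$ attached to the same piece, and form the matrix $((t_i/R)^\alpha)_{i\le J,\,|\alpha|\le p}$. By Taylor's formula for the functions $\chi^\alpha$, it is within $C\rho^j$ of a matrix of rank at most $j^{k-1}\le J/2$. So its determinant has modulus at most $C\rho^{jJ/2}<R^{-pJ}$. The determinant lies in $R^{-pJ}\Z$, and therefore vanishes. Hence one nonzero polynomial of degree at most $p$ vanishes at all integer points attached to the piece.
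\end{proof}

\begin{prop}\label{count}
There is $D=D(d,b,\kappa)$, and there are $A,C$ depending also on $\gamma,\tau$, with the following property. Let $\omega$ satisfy \eqref{DC2}, and let $Y\subset[0,1]^b$ have complexity $B$. Suppose that $\len(Y\cap\cC)\le m^{-A}$ for every curve $\cC$ of degree at most $D$. Then, for every $\theta\in\R^b$,
\[
\#\{x\in Q_m:\ \theta+x\omega\in Y+\Z^b\}\le B^Cm^{\kappa/2}.
\]
\end{prop}
\begin{proof}
Assume that $\theta\in[0,1)^b$ and that $m$ is large. Put $n=d+b$, $R=dm+2$, $\delta=m^{-A}$, $\rho_0=\kappa/(2n)$ and $\Pi(x,k)=\theta+x\omega-k$. We prove the following by induction on $j$. If $V\subset[-R,R]^n$ has dimension at most $j$ and bounded complexity, then at most $B^CR^{j\rho_0}$ integer points of $V$ are mapped into $Y$ by $\Pi$. The required $D$ depends only on $n$, $\rho_0$ and the complexity bound for $V$. The case $j=0$ is trivial, and the case $V=[-R,R]^n$ is the proposition.

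By cell decomposition, we may assume that $V$ is the graph of a $C^1$ map of bounded complexity over an open subset $U$ of a coordinate $j$-plane. Let $\iota:U\to V$ be the parametrization, and let $g=\Pi\circ\iota$. Put
\[
U_0=\{|\nabla g|\le\delta^{1/2}\},\qquad U_1=g^{-1}(Y)\setminus U_0 .
\]
By (SA3), $g(U_0)$ is covered by boundedly many sets of diameter $CR\delta^{1/2}$. By \eqref{DC2}, distinct integer points of $[-R,R]^n$ have $\Pi$-images at least $cR^{-\tau}$ apart. So $\iota(U_0)$ contains boundedly many integer points.

The image under $g$ of a line parallel to an axis has dimension at most one and bounded complexity. Each of its projections to a coordinate plane lies in the zero set of a nonzero polynomial of bounded degree. By B\'ezout's theorem, the image therefore lies in a curve of bounded degree, and we take $D$ at least this large. Apply (SA4) on each such line to each component of $g$. With the hypothesis on $Y$, this gives $\mes U_1\le CR^{j-1}\delta^{1/2}$.

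The set $U_1$ has complexity $B^C$. By Lemma \ref{thin}, its integer points lie in $B^CR^{\rho_0}$ hypersurfaces $Z$ of bounded degree. Each set $\iota(U\cap Z)$ has dimension less than $j$ and bounded complexity, so the induction hypothesis applies to it.
\end{proof}

\section{Cartan estimates and Schur complements}

\begin{lem}\label{cartan}
Let $\theta_0\in\R^b$, and let $f$ be holomorphic on $B(\theta_0,20r)\subset\C^b$ with $|f|\le1$. Suppose that $|f|\ge e^{-M'}$, where $M'\ge1$, at some real point of $B(\theta_0,r)$. Then the real points of $B(\theta_0,r)$ where $|f|\le e^{-M}$ have measure at most $Cr^be^{-cM/M'}$.
\end{lem}
This is Cartan's estimate \cite[Lecture 11]{Lev96} on the lines through the given point, integrated in polar coordinates. We also need a version that is uniform over curves, including singular ones.

\begin{lem}\label{curve}
Let $\cC$ be a curve of degree at most $D$, and let $f$ be holomorphic on $B(z_0,4r)$ with $|f|\le1$. Let $M\ge2M'\ge2$ and $K\subset\cC\cap B(z_0,r)\cap\{|f|\le e^{-M}\}$. Suppose that every connected subset of $\cC\cap B(z_0,3r)\cap\{|f|<e^{-M'}\}$ that meets $K$ has diameter less than $r$. Then $\len K\le Cre^{-cM/M'}$, where $C,c$ depend only on $b$ and $D$.
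\end{lem}
\begin{proof}
Work on the normalization of $\cC$. Let $U$ be the union of those components of $\{|z-z_0|<3r,\ |f|<e^{-M'}\}$ that meet the preimage of $K$. Then $U\subset\{|z-z_0|<2r\}$ and $|f|=e^{-M'}$ on $\partial U$. Define $\varphi=\log|f|$ on $U$ and $\varphi=\max(\log|f|,-M')$ elsewhere. This function is subharmonic.

Let $\chi$ be a smooth cutoff, supported in $B(z_0,3r)$ and equal to $1$ on $B(z_0,2r)$. The area of $\cC\cap B(z_0,3r)$ is at most $CDr^2$, since each coordinate is constant or at most $D$-to-one on each irreducible component. On the support of $dd^c\chi$ we have $-M'\le\varphi\le0$. So the number $\nu$ of zeros $\zeta$ of $f$ in $U$, with multiplicity, satisfies
\[
\nu\le C\int\chi\,dd^c\varphi=C\int\varphi\,dd^c\chi\le CM'.
\]
For each coordinate $z_i$, the function $e^{-M'}f^{-1}\prod_\zeta\frac{z_i-z_i(\zeta)}{4r}$ is holomorphic on $U$, and its modulus is at most $1$ on $\partial U$. Hence $\prod_\zeta|z_i-z_i(\zeta)|\le(4r)^\nu e^{-M/2}$ on $K$. If $\nu=0$, then $K$ is empty. Otherwise, by Cartan's lemma for polynomials \cite[Lecture 11]{Lev96}, $z_i(K)$ is covered by discs whose radii sum to at most $Cre^{-M/(2\nu)}$.
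\end{proof}

\begin{lem}\label{schur}
Let $T(\zeta)$ be a holomorphic square matrix function with $\|T(\zeta)-T(\zeta_0)\|\le\eta/2$, where $\eta\le\frac12$. Suppose that $T(\zeta_0)$ has at most $\nu$ singular values below $\eta$. Then there is a holomorphic $f$ with $|f|\le1$ such that $T$ is invertible where $f\neq0$, and
\[
\|T^{-1}\|\le4\eta^{-1}|f|^{-1},\qquad|f|\ge(1+\|T^{-1}\|)^{-\nu}.
\]
\end{lem}
\begin{proof}
Use the singular bases of $T(\zeta_0)$, and let the block $T_{11}$ correspond to the singular values below $\eta$. Then $\|T_{11}\|\le3\eta/2$, $\|T_{12}\|,\|T_{21}\|\le\eta/2$ and $\|T_{22}^{-1}\|\le2/\eta$. The Schur complement $\Sigma=T_{11}-T_{12}T_{22}^{-1}T_{21}$ has size at most $\nu$ and norm at most $1$. The block inversion formula gives $\|\Sigma^{-1}\|\le\|T^{-1}\|\le2\|\Sigma^{-1}\|+2/\eta$. Take $f=\det\Sigma$, and note that $\|\Sigma^{-1}\|^{-\nu}\le|f|\le\|\Sigma^{-1}\|^{-1}$. If the first block is empty, take $f=1$.
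\end{proof}

\section{On Condition \ref{ND}}

\begin{lem}\label{cpt}
Let $v$ be $D$-nondegenerate, and bounded and holomorphic on $\{|\Im z|<10r_0\}$. There are $h\in(0,r_0)$ and $\eta_0>0$ with the following property. For no real $E$ and no curve $\cC$ of degree at most $D$ does $\cC\cap\{|v-E|<\eta_0\}$ contain a connected set that meets $\{|\Im z|\le2h\}$ and has diameter in $[r_0,6r_0]$.
\end{lem}
\begin{proof}
Otherwise, let $h,\eta_0\to0$, translate by integer vectors, and pass to a Hausdorff limit. We obtain a continuum of diameter at least $r_0$ which contains a real point $\theta$ and on which $v$ is constant. By compactness of the Chow variety, it lies in a curve of degree at most $D$. One of the finitely many branches at $\theta$ contains points of the continuum accumulating at $\theta$. By the identity theorem, $v$ is constant on that branch, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ex}]
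Let a trigonometric polynomial $v$ be constant on a branch, at a real point $\theta$, of an irreducible curve $\cC$. Then it is constant on $\cC$. By Ax's theorem \cite{Ax71}, the Zariski closure of $\{(e^{2\pi iz_1},\dots,e^{2\pi iz_b}):z\in\cC\}$ in $(\C^*)^b$ is a coset of a subtorus. This coset has positive dimension and contains the image of $\theta$. So $v$ is constant on a line $\theta+\R\xi$ with $\xi\in\Z^b\setminus\{0\}$. This cannot happen for $\sum_i2^i\cos2\pi\theta_i$, because each amplitude exceeds the sum of the smaller ones.

Now consider real trigonometric polynomials of degree at most $p>b/2$ in each variable. For fixed $\theta$ and $\xi$, constancy on $\theta+\R\xi$ imposes at least $2p$ independent real linear conditions. Since $\theta$ has $b$ parameters and there are countably many $\xi$, almost every such polynomial is nondegenerate. Density now follows from Fej\'er's theorem.

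For openness, let $v$ be $D$-nondegenerate and let $\sup|v'-v|<\eta_0$ on the strip. Suppose that $v'$ is constant on a branch, at a real point, of a curve of degree at most $D$. An affine curve has no compact components, so $v'$ is constant on a connected subset of the curve that contains this point and has diameter in $[r_0,6r_0]$. This contradicts Lemma \ref{cpt}.
\end{proof}

\end{document}
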